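\documentclass{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\bp{\mathbf{p}}
\newcommand\rel{\mathcal{R}}
\newcommand\mon{\mathcal{N}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Minimal polynomials of small stretch factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be the stretch factor of a pseudo-Anosov map of a surface $S$, with $\lambda^{|\chi(S)|}\le L$. We show that, apart from cyclotomic factors, the minimal polynomial of $\lambda$ is a specialization of one of finitely many polynomials depending only on $L$. To do so, we prove Schinzel's conjecture on the factorization of lacunary polynomials, reciprocal ones included, whenever the constant term is $1$ and the other exponents are of comparable size. As an example, we find the minimal polynomials of the Lanneau--Thiffeault numbers in large genus without assuming Lehmer's conjecture.
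\end{abstract}

\maketitle

\section{Introduction}

A pseudo-Anosov map of an orientable surface $S$ of finite type has a {\em stretch factor} $\lambda>1$, which is an algebraic integer. We call $\lambda$ {\em $L$-small} if $\lambda^{|\chi(S)|}\le L$. For suitable $L$, this includes the least stretch factor in every genus \cite{Pe}. A {\em specialization} of a Laurent polynomial $F(z_1,\dots,z_s)$ is a polynomial
$$F_\ba(t)=F(t^{a_1},\dots,t^{a_s}),\qquad \ba\in\Z^s .$$

By work of McMullen \cite{Mc1} and Farb, Leininger, and Margalit \cite{FLM}, the $L$-small stretch factors are roots of specializations of finitely many polynomials. This does not identify their minimal polynomials, since a specialization may factor (see \cite{LRRSV} for examples). Filaseta and Garoufalidis \cite{FG} single out the problem of finding them. It leads to a conjecture made by Schinzel in 1965.

Say that $\ba$ is {\em $h$-generic} if $\gamma\cdot\ba\ne0$ for every nonzero $\gamma\in\Z^s$ of sup norm $|\gamma|\le h$. Say that $F$ is {\em irreducible along $\ba$} if it is irreducible in the group ring $\Q[\Lambda]$ for every lattice $\Z^s\subset\Lambda\subset\Q^s$ with $\Lambda\cdot\ba\subset\Z$. For instance, if $F(z_1^m,\dots,z_s^m)$ is irreducible for all $m$, then $F$ is irreducible along every $\ba$. The core of the conjecture is the following statement (see \cite[Conjecture 2.1]{AS} for the formulation with matrices).

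\begin{conjecture}[\cite{S1}]\label{conj}
For each $F$ there is an $h$ such that, if $\ba$ is $h$-generic and $F$ is irreducible along $\ba$, then $F_\ba$ has at most one non-cyclotomic irreducible factor, counted with multiplicity.
\end{conjecture}

Schinzel proved this for $s=1$ and, developing an idea of Ljunggren \cite{Lj}, for non-reciprocal $F$ \cite{S1,S2}. Amoroso and Sombra \cite{AS} proved a function field analogue. The reciprocal case has remained open, and it is the one needed here, because Teichm\"uller polynomials are reciprocal. Dimitrov's theorem \cite{Di} gives lower bounds for the degrees of the factors (compare \cite{GJ}). These limit the number of factors, but not in general to one. In \cite{FG}, one reciprocal family is treated, for part of the range of $\ba$, under Lehmer's conjecture.

We prove the following.

\begin{theorem}\label{thmpA}
For each $L$ there is a finite set $\mathcal H$ of integer Laurent polynomials with this property. Let $\lambda>1$ be an $L$-small stretch factor, or the spectral radius of an irreducible non-negative integer $N\times N$ matrix with $\lambda^N\le L$. Then some specialization of some $H\in\mathcal H$ is the minimal polynomial of $\lambda$ times a product of cyclotomic polynomials and a unit $\pm t^j$.
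\end{theorem}

We deduce this from a case of Conjecture~\ref{conj}. Let
\begin{equation}\label{eqF}
F=1+\sum_{i=1}^r c_iz^{\gamma_i},\qquad c_i\in\Z\setminus\{0\}.
\end{equation}
For $0<\delta<1$, call $\ba$ {\em $\delta$-balanced} if the numbers $n_i=\gamma_i\cdot\ba$ are positive and $\min n_i\ge\delta\max n_i$.

\begin{theorem}\label{thmain}
Given $F$ as in (\ref{eqF}) and $\delta$, there is an $h$ such that the following holds. If $\ba$ is $\delta$-balanced and $h$-generic, and $F$ is irreducible along $\ba$, then $F_\ba$ has at most one non-cyclotomic irreducible factor, counted with multiplicity.
\end{theorem}

The number of variables is arbitrary, and no balanced vectors are excluded other than those the conjecture itself excludes. In particular, the theorem applies to one-parameter families such as $F(t,t^n)$, where the known examples of least dilatation lie. We do not prove Conjecture~\ref{conj} in full, since we use both the constant term $1$ and the balance condition. Small stretch factors satisfy both automatically.

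Our approach has a parallel in the method of Macasieb and Mattman \cite{MM} for trace fields of pretzel knots. Unable to show that their polynomials are irreducible, they work with what an unknown irreducible factor inherits. They put the polynomials in lacunary closed form, reduce modulo $2$ and $3$, and draw conclusions about the discriminant of the factor. We use three loosely analogous ingredients, with all primes at once. The lacunary form gives a short recurrence for the power sums $p_k$ of the unknown factor. Reduction modulo a prime $\ell$ gives $p_{k\ell}\equiv p_k$, a congruence also central to \cite{Di,Do}. The discriminant bounds the size of the $p_k$. Together these determine the factor.

Section~\ref{secprelim} collects facts about balanced polynomials. In Section~\ref{secfactor} we state two propositions about an irreducible factor and derive both theorems from them. The propositions are proved in Sections~\ref{secfew} and~\ref{secshort}. Section~\ref{secTeich} applies our results to Teichm\"uller polynomials.

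\section{Balanced Polynomials and Cyclotomic Factors}\label{secprelim}

A {\em lattice} is a free abelian group $\Lambda$ of finite rank. The ring $\Q[\Lambda]$, with monomials $z^\gamma$, has unique factorization. A homomorphism $\bb:\Lambda\to\Z$, written $\gamma\mapsto\gamma\cdot\bb$, specializes $A\in\Q[\Lambda]$ to $A_\bb\in\Q[t^{\pm1}]$.

An irreducible element is {\em cyclotomic} if it divides $1-z^\gamma$ for some $\gamma\ne0$. Let $\omega(A,\Lambda)$ be the number of non-cyclotomic irreducible factors of $A$, with multiplicity; in one variable we write $\omega(f)$. Suppose $\Lambda$ has index $q$ in $\Lambda'$. If an irreducible $H\in\Q[\Lambda]$ has a factor in $\Q[\Lambda']$ dividing $1-z^\gamma$, then $H$ divides $1-z^{q\gamma}$. So the factors in $\Q[\Lambda']$ of a non-cyclotomic irreducible are non-cyclotomic.

In this section $F\in\Z[\Lambda]$ has the form (\ref{eqF}), where the $\gamma_i$ need not be distinct, and $\bb$ is $\delta$-balanced. Put $B=1+\sum|c_i|$ and
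\begin{equation}\label{eqf}
f=F_\bb=1+\sum_{i=1}^rc_it^{n_i},\qquad \delta N\le n_i\le N=\max n_i.
\end{equation}
Let $\Pi$ be the convex hull of $0$ and the $\gamma_i$. Newton polytopes add under multiplication, and $0$ is a vertex with coefficient $1$. So each factor of $F$ can be normalized to have integer coefficients, constant term $1$, and exponents in $\Pi$. We always do this. In particular, the cyclotomic polynomial $\Phi_1$ is $1-t$.

\begin{lemma}\label{lemroots}
Write $f=\prod(1-\alpha t)$ and $M=(r+1)!$.
\begin{itemize}
\item[(i)] Each $|\alpha|\le B^{1/(\delta N)}$, and $\omega(f)\le 4\log B/(\delta\log2)$.
\item[(ii)] The cyclotomic part of $f$ divides $\prod_i(1-t^{Mn_i})^r$.
\end{itemize}
\end{lemma}

\begin{proof}
If $|\alpha|>1$, then $1\le B|\alpha|^{-\delta N}$. By \cite{Di}, a nonzero algebraic integer of degree $n$ that is not a root of unity has a conjugate of modulus at least $2^{1/(4n)}$. So each non-cyclotomic factor has degree at least $\delta N\log2/(4\log B)$. This proves (i).

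Let $\zeta$ be a root of unity with $f(\zeta)=0$. Mann's theorem \cite{Ma} says that, in a minimal vanishing rational combination of $k$ roots of unity, the ratios of the roots have order dividing $k!$. Applied to a minimal vanishing subsum containing the term $1$, it gives $\zeta^{Mn_i}=1$ for some $i$. By Vandermonde's determinant, a nonzero root of $f$ has multiplicity at most $r$.
\end{proof}

As in \cite{S2}, divisibility can be lifted when no exponents collide.

\begin{lemma}\label{lemlift}
Let $A\in\Q[\Lambda]$, and suppose $0\le\gamma\cdot\bb\le KN$ for each exponent $\gamma$ of $A$. Let $E$ be the set of sums $\gamma+\sum k_i\gamma_i$, where $\gamma$ is an exponent of $A$, $k_i\in\Z_{\ge0}$, and $\sum k_i\le(K+1)/\delta$. If $\bb$ is injective on $E$ and $f$ divides $A_\bb$, then $F$ divides $A$.
\end{lemma}

\begin{proof}
Let $Q$ be the sum of the terms $z^\gamma$ of $A\sum_{k\ge0}(1-F)^k$ with $\gamma\cdot\bb\le KN$. These arise only from $k\le K/\delta$, so the exponents of $A-FQ$ lie in $E$. Now $Q_\bb$ is the truncation of $A_\bb/f$ at degree $KN$, and $A_\bb/f$ is a polynomial of degree at most $KN$. Thus $(A-FQ)_\bb=0$, and injectivity gives $A=FQ$.
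\end{proof}

\begin{lemma}\label{lemspec}
There is a constant $C=C(r,\delta)$ such that $\omega(f)\ge\omega(F,\Lambda)$ whenever $\bb$ is injective on $\Lambda\cap C\Pi$.
\end{lemma}

\begin{proof}
Let $H$ be an irreducible factor of $F$ with $\omega(H_\bb)=0$, and put $Z=\prod_i(1-z^{M\gamma_i})^r$. By Lemma~\ref{lemroots}, $H_\bb$ divides $Z_\bb$. So $f$ divides $A_\bb$, where $A=ZF/H$. The exponents of $A$ lie in $(r^2M+1)\Pi$, so Lemma~\ref{lemlift} applies for suitable $C$. Hence $H$ divides $Z$ and is cyclotomic.
\end{proof}

The next lemma is a version of results of Ritt \cite{Ri} and Schinzel \cite{S1}.

\begin{lemma}\label{lemRitt}
Let $F\in\Z[\Z^s]$ have a balanced vector. There is an $m_0$ such that, for every lattice $\Z^s\subset\Lambda\subset\Q^s$, the non-cyclotomic irreducible factors of $F$ in $\Q[\Lambda]$ have their exponents in $\frac1{m_0}\Z^s$.
\end{lemma}

\begin{proof}
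After decreasing $\delta$, the $\delta$-balanced vectors contain an open cone. Given $m$, choose one in $m\Z^s$ that is injective on $\frac1m\Z^s\cap C\Pi$. Lemmas~\ref{lemroots} and~\ref{lemspec} then bound $\omega(F,\frac1m\Z^s)$ independently of $m$. Let $m_0$ maximize it. The non-cyclotomic irreducible factors for $m_0$ stay irreducible for all multiples of $m_0$, and every factor in the statement is a product of them.
\end{proof}

\section{The Factors of a Balanced Polynomial}\label{secfactor}

Let $f$ be as in (\ref{eqf}), and let $g$ be a non-cyclotomic irreducible factor of $f$ with $g(0)=1$. Write $\theta=t\,d/dt$.

Every $R\in1+t\Z[[t]]$ has a unique {\em Euler product} $R=\prod_{d\ge1}(1-t^d)^{e_d}$ with $e_d\in\Z$. We call $d$ {\em active} if $e_d\ne0$. The {\em power sums} of $R$ are defined by $-\theta R/R=\sum_{k\ge1}p_kt^k$, so that
\begin{equation}\label{eqmob}
p_k=\sum_{d\mid k}de_d,\qquad de_d=\sum_{k\mid d}\mu(d/k)p_k .
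\end{equation}
In particular, $p_{k\ell}\equiv p_k \bmod \ell$ for every prime $\ell$. The integrality of the $e_d$ is a convenient way to record the reductions of $R$ modulo all primes.

The following two results are proved in Sections~\ref{secfew} and~\ref{secshort}, the second using the first. In both, $\epsilon>0$ is arbitrary and $N$ is large in terms of $B$, $\delta$, and $\epsilon$.

\begin{proposition}\label{propfew}
There is a product $\Psi$ of integer powers of cyclotomic factors of $f$ such that the Euler product of $g/\Psi$ satisfies $\sum_{d\le2N}|e_d|\le N^\epsilon$.
\end{proposition}

\begin{proposition}\label{propshort}
There are an integer $J\le N^\epsilon$ and a rational function $G\in\Q(t)$ with the following properties, where $W=\prod_{i=1}^r\prod_{j=1}^J(1-t^{jn_i})$.
\begin{itemize}
\item[(i)] Every zero or pole of $G/g$ in $\C$ is a zero of $W$.
\item[(ii)] $P=-Wf\,\theta G/G$ is a polynomial, and each of its exponents has the form $\frac1q\sum m_in_i$ for integers $1\le q\le N^\epsilon$ and $|m_i|\le N^\epsilon$.
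\end{itemize}
\end{proposition}

Granting these, we turn to the theorems.

\begin{proof}[Proof of Theorem~\ref{thmain}]
We may assume that $F$ is irreducible and non-cyclotomic and that $\delta$ is rational. Intersecting $\Z^s$ with the span of the $\gamma_i$, we may also assume that they span $\Q^s$. If $s=1$, the hypothesis says that $F_\ba$ is irreducible. So let $s\ge2$, and let $m_0$ be given by Lemma~\ref{lemRitt}.

Call $\ba$ {\em bad} if it satisfies the hypotheses of the theorem but $\omega(F_\ba)\ge2$. Suppose there are bad vectors, and choose one with $N=\max n_i$ least. Since $h<|\ba|\ll N$, we can make $N$ as large as we like by choosing $h$ large.

Apply Proposition~\ref{propshort} to a factor $g$ of $f=F_\ba$, and put $K=N^\epsilon$. We call a quantity {\em small} if it is at most $K^{O(1)}$, where the exponent depends only on $s$. We will produce a small bad vector. For $\epsilon$ small enough in terms of $s$, this contradicts the choice of $\ba$.

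\smallskip
{\em Step 1: lifting the factorization.} We have
$$\frac{P(P+W\theta f)}{f}=-W^2f\cdot\frac{\theta G}{G}\cdot\frac{\theta(f/G)}{f/G}.$$
The two logarithmic derivatives have only simple poles. Away from the zeros of $W$, these occur at zeros of $f$, and both occur only at multiple zeros of $f$. Hence $f$ divides $P(P+W\theta f)$.

Replace each monomial $t^k$ of $P$ by $z^\nu$, where $\nu=\frac1q\sum m_i\gamma_i$ is as in Proposition~\ref{propshort}(ii) and $\nu\cdot\ba=k$. Call the result $\tilde P$. Put
$$\tilde W=\prod_{i,j}(1-z^{j\gamma_i}),\qquad \tilde F=\sum_i c_in_iz^{\gamma_i},\qquad A=\tilde P(\tilde P+\tilde W\tilde F).$$
Then $A_\ba=P(P+W\theta f)$. The set $E$ attached to $A$ in Lemma~\ref{lemlift} consists of vectors with small numerators and denominators. Choose a small $U\ge K$ such that each difference of two elements of $E$ is a rational multiple of an integer vector of norm at most $U$.

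Let $\rel\subset\Q^s$ be spanned by the integer vectors of norm at most $U$ that are orthogonal to $\ba$. Bars will denote images in $\Q^s/\rel$. By construction, $\ba$ descends to this quotient and is injective on $\bar E$. Let $\Lambda_1$ be the image of $\Z^s$, and let $\Lambda'$ be generated by $\Lambda_1$ and the $\bar\nu$. Then $\ba$ is integral on $\Lambda'$. By Lemma~\ref{lemlift}, $\bar F$ divides $\bar A$ in $\Q[\Lambda']$.

We claim that $\omega(\bar F,\Lambda')\ge2$. Otherwise, since $\omega(f)>0$, there is exactly one non-cyclotomic irreducible factor $H$ of $\bar F$. Then $H_\ba$ and $f$ vanish to the same order at every point of $\C^*$ other than a root of unity. Also $H$ divides the image of $\tilde P$ or that of $\tilde P+\tilde W\tilde F$. In the first case, $\theta G/G$ has poles only at roots of unity, which is false at the zeros of $g$. In the second case the same holds for $\theta(f/G)/(f/G)$, so $\omega(f)=1$. This proves the claim.

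As $F$ is irreducible along $\ba$, the claim shows that $\rel\ne0$. In particular, $h<U$.

\smallskip
{\em Step 2: bounding the denominators.} We next find a lattice $\Lambda_1\subset\Lambda''\subset\Lambda'$ and an integer $q\le K$ with $q\Lambda''\subset\Lambda_1$ and $\omega(\bar F,\Lambda'')\ge2$. If $\omega(\bar F,\Lambda_1)\ge2$, take $\Lambda''=\Lambda_1$. Otherwise $\bar F$ has one non-cyclotomic irreducible factor $H_1\in\Q[\Lambda_1]$, and $H_1$ is reducible in $\Q[\Lambda']$.

Let $\kappa$ be the fraction field of $\Q[\Lambda_1]/(H_1)$. For a lattice $\Lambda$ between $\Lambda_1$ and $\Lambda'$, the algebra $\kappa_\Lambda=\Q[\Lambda]\otimes_{\Q[\Lambda_1]}\kappa$ is a field exactly when $H_1$ is irreducible in $\Q[\Lambda]$. Let $\Lambda_\ell/\Lambda_1$ be the $\ell$-primary part of $\Lambda'/\Lambda_1$. Then $\kappa_{\Lambda'}$ is the tensor product over $\kappa$ of the $\kappa_{\Lambda_\ell}$, whose dimensions are pairwise coprime. So some $\kappa_{\Lambda_\ell}$ is not a field. The group $\Lambda_\ell/\Lambda_1$ has exponent at most $K$, because it is generated by elements of $\ell$-power order at most $K$. Take $\Lambda''=\Lambda_\ell$.

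\smallskip
{\em Step 3: a small bad vector.} We construct a small $\bb\in\Z^s\cap\rel^\perp$ such that
\begin{itemize}
\item[(a)] $\bb\equiv\ba \bmod m_0q$;
\item[(b)] $\bb$ is $\delta$-balanced;
\item[(c)] $\gamma\cdot\bb\ne0$ for all $\gamma\in\Z^s\setminus\rel$ with $|\gamma|\le U^2$.
\end{itemize}
By Cramer's rule, $\rel^\perp$ has a basis of small integer vectors $\bp_1,\dots,\bp_e$. The balance condition is given by a fixed finite set of nonzero integer linear forms, and these are strictly positive at $\ba$ when $h$ is large. So the polyhedron in $\rel^\perp$ on which they are all at least $1$ is nonempty. By Cramer's rule again, it contains a small integer point $\bp$.

Reduce $\ba$ modulo the vectors $m_0q\bp_j$ to a small vector $\ba_0$, and consider
$$\bb=\ba_0+m_0q\Big(y\bp+\sum_j y_j\bp_j\Big),\qquad 0\le y_j\le Y,$$
where $Y$ is the number of vectors $\gamma$ in (c). We can fix a small positive integer $y$ so that (b) holds for all these $y_j$. Each $\gamma$ in (c) rules out at most $(Y+1)^{e-1}$ of the $(Y+1)^e$ integer choices, so some choice remains.

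By (a), $\bb$ is integral on $\Lambda''$. By (a) and Lemma~\ref{lemRitt}, $F$ is irreducible along $\bb$. No nonzero integer vector of norm at most $h$ lies in $\rel$, so $\bb$ is $h$-generic by (c).

Finally, let $\nu$ be a difference of two elements of $\Lambda''\cap C\bar\Pi$. Then $q\nu$ has a preimage in $\Z^s$, and also a real preimage of norm $O(q)$. Adjusting the former by the generators of $\rel$ gives an integer preimage of norm $O(q+U)\le U^2$. So, by (c), $\bb$ is injective on $\Lambda''\cap C\bar\Pi$. Lemma~\ref{lemspec} now gives $\omega(F_\bb)\ge\omega(\bar F,\Lambda'')\ge2$, and $\bb$ is bad.
\end{proof}

\begin{corollary}\label{corfinite}
Given $B$ and $\delta$, there is a finite set $\mathcal H$ of integer Laurent polynomials such that every non-cyclotomic irreducible factor of every $f$ as in (\ref{eqf}) is the non-cyclotomic part of a specialization of some $H\in\mathcal H$.
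\end{corollary}

\begin{proof}
Each $f$ is a $\delta$-balanced specialization of one of the finitely many polynomials $1+\sum c_iz_i$. So it suffices to treat the $\delta$-balanced specializations $F_\ba$ of a single $F$. We use induction on $s$, the case $s=0$ being empty.

Take $m_0$ from Lemma~\ref{lemRitt} and let $\Lambda=\{\gamma\in\frac1{m_0}\Z^s:\gamma\cdot\ba\in\Z\}$. There are finitely many possibilities for $\Lambda$, and hence for the non-cyclotomic irreducible factors $H$ of $F$ in $\Q[\Lambda]$. By Lemma~\ref{lemRitt}, each $H$ is irreducible along $\ba$. The exponents of $H$ lie in $\Pi$, so $\ba$ is $\delta'$-balanced for $H$, with $\delta'$ independent of $\ba$.

If $\ba$ is $h$-generic for large enough $h$, Theorem~\ref{thmain} applies to each $H$, and these $H$ account for all the non-cyclotomic factors of $F_\ba$. Otherwise $\ba$ is orthogonal to one of finitely many primitive vectors $\gamma$, and we apply the induction hypothesis to the image of $F$ in $\Z[\Z^s/\Z\gamma]$.
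\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpA}]
A pseudo-Anosov map has a Markov partition with at most $9|\chi(S)|$ rectangles (see \cite{FLM}). Replacing $L$ by $L^9$, we need only consider an $N\times N$ matrix $T$ as in the statement. The following counting argument is in the spirit of \cite{FLM,Mc2}.

The directed graph of $T$ is strongly connected and is not a single cycle. The ratio of any two entries of a Perron eigenvector is at most $\lambda^N\le L$. So at most $L\lambda^k$ paths of length $k$ start at any given vertex.

For each simple cycle, walk to it from a fixed vertex in fewer than $N$ steps and then follow it. Different cycles give different paths of length $2N$, so there are at most $L^3$ simple cycles. Given a simple cycle of length $n$, choose an edge that starts on it but does not belong to it. Going round the cycle $j$ times, $0\le j\le(N-1)/n$, and then taking this edge, we obtain at least $N/n$ different paths of length $N$ from one vertex. Hence $n\ge N/L^2$.

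Now $\det(I-tT)$ is a signed sum of the monomials $t^{\text{total length}}$ over all sets of disjoint simple cycles. So it has the form (\ref{eqf}), with $B\le2^{L^3}$ and $\delta=L^{-2}$. Apply Corollary~\ref{corfinite} to the factor vanishing at $1/\lambda$, and replace $t$ by $1/t$.
\end{proof}

\section{$g$ has few Euler factors}\label{secfew}

Here we prove Proposition~\ref{propfew}. Implied constants and $o(1)$ terms depend only on $B$, $\delta$, and $\epsilon$. We use the divisor bound $\tau(k)=N^{o(1)}$ for $k\le N^2$ throughout. Put $c_0=1$ and $n_0=0$, and for a sequence $x$ write
$$(f*x)_k=\sum_{i=0}^rc_ix_{k-n_i}.$$

We begin with the discriminant, which we use much as in \cite{Mi}.

\begin{lemma}\label{lemdisc}
The Euler product of $g$ satisfies $\sum_{d\le2N}de_d^2\le N^{1+o(1)}$.
\end{lemma}

\begin{proof}
Write $g=\prod(1-\alpha_it)$, so that $p_k=\sum\alpha_i^k$. Put $\rho=B^{-2/(\delta N)}$ and $\beta_i=\rho\alpha_i$. By Lemma~\ref{lemroots}, $1-|\beta_i|^2\gg1/N$. For $i\ne j$ we have $|1-\beta_i\bar\beta_j|\ge|\beta_i-\beta_j|$, as both points lie in the unit disc. Moreover, $\prod_{i\ne j}|\alpha_i-\alpha_j|\ge1$, since the discriminant of $g$ is a nonzero integer. Therefore
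$$\sum_{k\ge1}\frac{\rho^{2k}p_k^2}{k}=-\sum_{i,j}\log|1-\beta_i\bar\beta_j|\le O(N\log N)+N^2\log\frac1\rho\ll N\log N.$$
So $\sum_{k\le2N}p_k^2/k\ll N\log N$. By (\ref{eqmob}), $de_d^2\le\frac{\tau(d)}{d}\sum_{k\mid d}p_k^2$. Summing over $d\le2N$ gives the result.
\end{proof}

The next lemma combines the recurrence with integrality. Let $\mon$ be the set of non-negative integer combinations of the $n_i$.

\begin{lemma}\label{lemprop}
Let $R\in1+t\Z[[t]]$ be a rational function whose zeros and poles in $\C$ are zeros of $f$. Let $D<N$, and put
$$u_k=\sum_{d\mid k,\ d\le D}de_d,\qquad
\Sigma=\{jd+\nu:\ j\ge1,\ d\in(D,N]\text{ active},\ \nu\in\mon\}.$$
Suppose $|(f*u)_k|<N$ for $N<k\le Z$. Then $e_k=0$ and $(f*u)_k=0$ for every $k\notin\Sigma$ with $N<k\le Z$.
\end{lemma}

\begin{proof}
The power sum $p_k$ is an integer combination of powers $\alpha^k$ with $f(1/\alpha)=0$. So $(f*p)_k=0$ for $k>N$. Put $v=p-u$.

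Let $k\notin\Sigma$ with $N<k\le Z$. By induction, we may assume that all active $d\in(D,k)$ lie in $\Sigma$. The set $\Sigma$ is closed under taking multiples and under adding elements of $\mon$. So no such $d$ divides $k$ or any $k-n_i$. Hence
$$ke_k=(f*v)_k=-(f*u)_k.$$
The right side has absolute value less than $k$, and $e_k$ is an integer, so both sides vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propfew}]
Put $\eta=\min(\epsilon,1)/(r+3)$, $D=N^{1-\eta}$, and $X=\lceil N^{1+\eta}\rceil$. Define $u$ and $\Sigma$ as in Lemma~\ref{lemprop} with $R=g$, and let $w=f*u$. Lemma~\ref{lemdisc} gives
\begin{equation}\label{eqmass}
\sum_{d\le D}d|e_d|\le N^{1+o(1)},\qquad \sum_{D<d\le2N}|e_d|\le N^{\eta+o(1)}.
\end{equation}
It also gives $d|e_d|\le(DN^{1+o(1)})^{1/2}$ for $d\le D$. Hence $|w_k|\le N^{1-\eta/2+o(1)}<N$ for $N<k\le2X$. By Lemma~\ref{lemprop}, on the interval $I=(X,2X]$ the sequence $w$ vanishes outside $\Sigma$. Counting the choices of $d$, $j$, and $\nu$, we have
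\begin{equation}\label{eqSigma}
|\Sigma\cap I|\le N^{\eta+o(1)}\cdot\frac{2X}{D}\cdot\Big(1+\frac{2X}{\delta N}\Big)^r=N^{(r+3)\eta+o(1)}.
\end{equation}

Write $\prod_{d\le D}(1-t^d)^{e_d}=\prod_{m\le D}\Phi_m^{E_m}$. Then $u=\sum_mE_m\rho_m$, where
$$\rho_m(k)=\sum_{\zeta}\zeta^k=\sum_{q\mid\gcd(m,k)}\mu(m/q)\,q$$
is Ramanujan's sum, $\zeta$ running over the primitive $m$th roots of unity. Recall that $|\rho_m(k)|\le\gcd(m,k)$.

Fix $m$ such that $E_m\ne0$ and $\Phi_m\nmid f$, and let $\xi=f*\rho_m$. By orthogonality, the periodic sequence $w\xi$ has mean value $E_m\sum_\zeta|f(\zeta)|^2$. The norm of $f(\zeta)$ is a nonzero integer, so $\sum_\zeta|f(\zeta)|^2\ge\varphi(m)$ by the inequality of arithmetic and geometric means.

Both $w$ and $\xi$ are linear combinations of indicator functions of residue classes. The absolute values of the coefficients sum to at most $B\sum_{d\le D}d|e_d|$ for $w$, and to at most $B\sum_{q\mid m}q$ for $\xi$. The intersection of two residue classes is a residue class or is empty, so the number of its points in $I$ differs from $X$ times its density by at most $1$. By (\ref{eqmass}),
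$$\Big|\sum_{k\in I}w_k\xi_k\Big|\ge X|E_m|\varphi(m)-\varphi(m)N^{1+o(1)}\ge\tfrac12X|E_m|\varphi(m).$$
Only the terms with $k\in\Sigma$ contribute, and $|w_k|<N$. Thus
$$|E_m|\le\frac{2N}{X}\sum_{k\in\Sigma\cap I}\ \sum_{i=0}^r|c_i|\,\frac{\gcd(m,k-n_i)}{\varphi(m)}.$$

For $1\le k\le N^2$ we have
$$\sum_{m\le N}\frac{\gcd(m,k)}{\varphi(m)}\le N^{o(1)}\sum_{q\mid k}\ \sum_{m\le N,\ q\mid m}\frac qm=N^{o(1)}.$$
Summing over $m$ and using (\ref{eqSigma}), we conclude that
$$\sum_{\Phi_m\nmid f}|E_m|\le N^{(r+2)\eta+o(1)}.$$

Let $\Psi=\prod_{\Phi_m\mid f}\Phi_m^{E_m}$. Then
$$g/\Psi=\prod_{\Phi_m\nmid f}\Phi_m^{E_m}\prod_{d>D}(1-t^d)^{e_d}.$$
Each $\Phi_m$ is a product of at most $\tau(m)$ factors $(1-t^d)^{\pm1}$. Together with (\ref{eqmass}), this proves the proposition.
\end{proof}

\section{The exponents of $P$ are short combinations of the $n_i$}\label{secshort}

Here we prove Proposition~\ref{propshort}. Put $K=N^\eta$, where $\eta>0$ will be chosen at the end, and apply Proposition~\ref{propfew} with $\eta$ in place of $\epsilon$. From now on, $e_d$ and $p_k$ refer to $R=g/\Psi$. Thus
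\begin{equation}\label{eqK}
\sum_{d\le2N}|e_d|\le K,\qquad\text{and}\qquad (f*p)_k=0\ \text{ for }k>N.
\end{equation}
Let $D=N/K^2$. The active $d$ below and above $D$ need separate arguments.

\subsection{Case 1: $d\le D$}

\begin{lemma}\label{lemsmall}
Every active $d\le D$ divides $jn_i$ for some $i\ge1$ and some $1\le j\le K^4$.
\end{lemma}

\begin{proof}
We first show that, for $k\le D$,
\begin{equation}\label{eqgcd}
|p_k|\le BK^3\max_{i\ge1}\gcd(k,n_i).
\end{equation}
Put $Y=N/k\ge K^2$. For active $d\le2N$, write $d^*=d/\gcd(d,k)$. We choose a prime $\ell\in(Y,2Y]$ such that
\begin{itemize}
\item[(a)] $\ell$ is not equal to any $d^*$;
\item[(b)] no active $d$ with $d^*>K^2$ divides any $k\ell-n_i$ with $i\ge1$.
\end{itemize}
For given $d$ and $i$, the integers $\ell$ with $d\mid k\ell-n_i$ lie in at most one class modulo $d^*$. So (a) and (b) exclude at most $K+rK(1+Y/K^2)\le(2r+1)Y/K$ values. There are $\gg Y/\log N$ primes in the interval, so a suitable $\ell$ exists.

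By (a), the integers $k$ and $k\ell$ have the same active divisors, so $p_{k\ell}=p_k$. If an active $d$ divides $k\ell-n_i$, then $\gcd(d,k)$ divides $n_i$, and (b) gives $d\le K^2\gcd(k,n_i)$. Hence $|p_{k\ell-n_i}|\le K^3\gcd(k,n_i)$ by (\ref{eqK}). The recurrence at $k\ell$ now gives (\ref{eqgcd}).

If $d\le D$ is active, then (\ref{eqmob}) and (\ref{eqgcd}) give
$$d\le|de_d|\le\tau(d)BK^3\max_{i\ge1}\gcd(d,n_i).$$
So $j=d/\gcd(d,n_i)$ is at most $K^4$ for some $i$.
\end{proof}

Take $J=\lfloor K^4\rfloor$, define $W$ as in Proposition~\ref{propshort}, and let
$$G=\prod_{d>D}(1-t^d)^{e_d}=g\,\Psi^{-1}\prod_{d\le D}(1-t^d)^{-e_d}.$$
By Lemmas~\ref{lemroots}(ii) and~\ref{lemsmall}, every zero or pole of $G/g$ is a zero of $W$. This is part (i) of the proposition. Since $\theta G/G$ has simple poles and is bounded at infinity, $P=-Wf\,\theta G/G$ is a polynomial of degree at most $\deg(Wf)\le K^9N$.

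\subsection{Case 2: $d>D$}

Apply Lemma~\ref{lemprop} to $R$ and $D$. By (\ref{eqK}) we have $|(f*u)_k|\le BDK<N$ for all $k>N$, so there is no restriction on $Z$. Hence every active $d>D$ lies in $\Sigma$. It follows that the power sums $v_k$ of $G$ vanish for $k\notin\Sigma$.

The exponents of $Wf$ lie in $\mon$, so those of $P$ lie in $\Sigma\cap[1,K^9N]$. Each of them has the form
\begin{equation}\label{eqexp}
jd+\sum k_in_i,\qquad d\in(D,N]\text{ active},\quad j\le K^{11},\quad 0\le k_i\le K^9/\delta.
\end{equation}
In particular, $P$ has at most $K^{10r+12}$ terms.

\begin{lemma}\label{lemlarge}
Every active $d\in(D,N]$ has the form $\frac1q\sum m_in_i$, with $1\le q\le K^{10r+13}$ and $|m_i|\le K^{10r+16}$.
\end{lemma}

\begin{proof}
By (\ref{eqmob}), some divisor $k$ of $d$ has $v_k\ne0$. Then $k>D$, so $d/k<K^2$. Since $|v_k|\le KN$, only $O(\log N)$ primes divide $v_k$. For every other prime $\ell$, the congruence $v_{k\ell}\equiv v_k \bmod \ell$ shows that $v_{k\ell}\ne0$.

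Now $\sum_n v_nt^n=P/(Wf)$, and the power series $1/(Wf)$ has its exponents in $\mon$. So, for each such $\ell$, we can write $k\ell=\pi+\sum k_in_i$, where $\pi$ is an exponent of $P$ and $0\le k_i\le\ell/\delta$. The number of such primes below $K^{10r+13}$ exceeds the number of terms of $P$. So two of them, $\ell>\ell'$, have the same $\pi$. Subtracting gives $(\ell-\ell')k=\sum m_in_i$ with $|m_i|\le K^{10r+14}$. Multiplying by $d/k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propshort}]
Part (i) was proved above. By (\ref{eqexp}) and Lemma~\ref{lemlarge}, each exponent of $P$ has the form $\frac1q\sum m_in_i$ with $q$ and the $|m_i|$ at most $K^{10r+28}$. Take $\eta=\min(\epsilon,1)/(10r+28)$.
\end{proof}

\section{Specializations of Teichm\"uller polynomials}\label{secTeich}

Let $\Theta$ be the Teichm\"uller polynomial of a fibered face of a hyperbolic $3$-manifold. By \cite{Mc1}, the stretch factor of a fibered class $\ba$ is the largest root of $\Theta_\ba$. Also, $\Theta$ can be normalized to have constant term $1$, with all its other exponents positive on the open fibered cone. So the integer classes in a closed subcone are all $\delta$-balanced for a single $\delta$. Theorem~\ref{thmain} therefore reduces the factorization of $\Theta_\ba$, off finitely many hyperplanes, to that of $\Theta$ in finitely many lattices.

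We carry this out for the simplest pseudo-Anosov braid, whose Teichm\"uller polynomial is
$$\Theta=1-(x+1+x^{-1})y+y^2.$$
Its specializations $\Theta(t^a,t^b)$ give the small stretch factors of \cite{Hi,LT}. Their cyclotomic part is determined in \cite{FG}. It is shown there, assuming Lehmer's conjecture, that the remaining factor is irreducible when $a/b$ or $b/a$ is large enough. We can remove the assumption and widen the range.

\begin{theorem}\label{thmLT}
For each $0<\delta<1$ there is an $h$ with the following property. Let $a$ and $b$ be positive integers with $\min(a,b)\le(1-\delta)\max(a,b)$ and $\max(a,b)>h\gcd(a,b)$. Then the non-cyclotomic part of $\Theta(t^a,t^b)$ is irreducible.
\end{theorem}

\begin{proof}
The curve $\Theta=0$ is a double cover of the $x$-line, branched at the four roots of $(x^2+3x+1)(x^2-x+1)$. So it is irreducible of genus one. The zeros and poles of $x$ and $y$ are four points, at which their orders are $(\pm1,\pm1)$.

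Suppose that $x^iy^j$ is an $\ell$th power in the complex function field, where $\ell$ is a prime not dividing both $i$ and $j$. Then $\ell$ divides $i+j$ and $i-j$. So $\ell=2$ and $xy$ is a square. But a square root of $xy$ would have a single simple pole, which is impossible in genus one. By Kummer theory, $\Theta(x^m,y^m)$ is irreducible for every $m$.

If $a<b$, the vector $(a,b)$ is $\delta/2$-balanced for $\Theta$. If $b<a$, it is $\delta/2$-balanced for $-xy^{-1}\Theta=1+x+x^2-xy-xy^{-1}$. It is $h$-generic by hypothesis, so Theorem~\ref{thmain} gives at most one non-cyclotomic factor. There is at least one, because the normalized polynomial has opposite signs at $t=1$ and at either $t=0$ or $t=\infty$ when $a<b$, while for $b<a$ this follows from Lemma~\ref{lemspec} once $h$ is large.
\end{proof}

By \cite{FG}, the cyclotomic part of $\Theta(t,t^n)$ is $\Phi_6$ if $6\mid n$ and is trivial otherwise. This gives the minimal polynomials of the Lanneau--Thiffeault numbers.

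\begin{corollary}
For all sufficiently large $n$, the minimal polynomial of the largest root of
$$t^{2n}-t^{n+1}-t^n-t^{n-1}+1$$
is this polynomial if $6\nmid n$, and is its quotient by $t^2-t+1$ if $6\mid n$.
\end{corollary}

\end{document}
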